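# Near-optimal simulation of open and long-range quantum systems without geometric locality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Lindbladian on $n$ qubits with an arbitrary bounded-degree interaction graph can be simulated for time $T\ge1$, to diamond-norm error $\varepsilon$, with $nT\operatorname{polylog}(nT/\varepsilon)$ gates and depth $T\operatorname{polylog}(nT/\varepsilon)$. Such bounds were previously known for lattices. The same bounds hold for efficiently computable interactions decaying as $1/r^\alpha$ in $D$ dimensions, for every $\alpha\ge D$. For $\alpha<2D$ this is a polynomial improvement even without dissipation. Both results follow from one theorem that assumes no geometry. Its proof turns the elimination argument of Le Borgne and Marbach into a sampling algorithm.

## 1. Introduction

A system of $n$ qubits with bounded interaction strength per site occupies a space-time volume $nT$ when it evolves for time $T$. Can a quantum circuit reproduce the evolution with $\tilde O(nT)$ gates and depth $\tilde O(T)$, with only polylogarithmic dependence on the precision?

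### 1.1 Previous results

The answer is known to be yes in three settings.

- **Finite-range lattice Hamiltonians.** This is due to Haah, Hastings, Kothari and Low [2]; see [3] for a smaller overhead. The paper [2] also proves an $\tilde\Omega(nT)$ lower bound for piecewise constant Hamiltonians, even with ancillas and all-to-all gates.
- **Time-independent bounded-degree Hamiltonians.** This follows from the product formula of Murota, Dai and Koczor [4]. That formula runs terms backwards in time, which is impossible for dissipative terms.
- **Finite-range lattice Lindbladians.** This was proved in [6, 7, 8]; see also Mizuta [5]. On a lattice, a region of logarithmic diameter has polylogarithmic volume. On an expander it can contain every qubit.

To my knowledge, the question has remained open for Lindbladians on general graphs, and for general power-law interactions with $\alpha<2D$. The table compares gate counts.

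| System | Previous bounds | This paper |
|---|---|---|
| Lindbladian on any bounded-degree graph | $\tilde O(n^2T)$ [9, 10]; $O((nT)^{3/2}\varepsilon^{-1/2})$ [11] | $\tilde O(nT)$ |
| Power-law Hamiltonian, $D\le\alpha<2D$ | $n^{2-\alpha/(2D)}T\,(nT/\varepsilon)^{o(1)}$ [12] | $\tilde O(nT)$ |
| Power-law Hamiltonian, $0<\alpha<D$ | $n^{5/2-\alpha/D}T\,(nT/\varepsilon)^{o(1)}$ [12] | $\tilde O(n^{2-\alpha/D}T)$ |

The last two rows concern arbitrary efficiently computable couplings. Low, Su, Tong and Tran [12] reach our exponents there only under an additional low-rank hypothesis.

### 1.2 Results

Consider
$$\mathcal L_t(\rho)=-i[H(t),\rho]+\sum_{j\ge1}\Big(L_j\rho L_j^\dagger-\tfrac12\{L_j^\dagger L_j,\rho\}\Big),$$
$$H(t)=\sum_{a\in A_0}c_a(t)P_a,\qquad L_j=\sum_{a\in A_j}c_aP_a .$$
Here $c_a\ge0$, and $P_a$ is a Pauli string times a power of $i$, Hermitian when $a\in A_0$. Each jump $L_j$ has an *anchor* site $x_j$. Each term has a nonempty set $s(a)$ of at most $k\le n$ sites. This set contains the support of $P_a$, and contains $x_j$ if $a\in A_j$ with $j\ge1$.

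Assume that, for every site $x$ and time $t$,
$$\sum_{a\in A_0:\,x\in s(a)}c_a(t)\le g,\qquad \sum_{a\notin A_0:\,x\in s(a)}c_a\le\sqrt g. \tag{1}$$

Let $m$ be the number of terms. Assume that $H$ is constant on each of $m'$ equal cells of $[0,T]$. Put
$$\Lambda=\log\big(nmm'(2+gT)/\varepsilon\big).$$
From now on, $\tilde O$ hides a polynomial in $k$ and $\Lambda$. Since $m'$ enters only logarithmically, Lipschitz Hamiltonians are covered by discretization.

A *Hamiltonian query* specifies a site $x$ and a cell. It returns each $a\in A_0$ with $x\in s(a)$ with probability $c_a(t)/g$, and otherwise fails. A *jump query* does the same for $a\notin A_0$, with probability $c_a/\sqrt g$. The answer includes $P_a$, $s(a)$ and, for a jump, $j$ and $x_j$.

The system has *access cost* $Q\ge n$ if, for every $r$, a classical circuit of size $Q\operatorname{poly}(k,\Lambda,r)$ and depth $\operatorname{poly}(k,\Lambda,r)$ answers any $n$ queries. The circuit has bounded fan-in and fan-out. Each answer must depend only on its own query and its own $\operatorname{poly}(k,\Lambda,r)$ random bits, and must have total variation error at most $2^{-r}$.

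Our quantum circuits use ancillas and arbitrary one- and two-qubit gates, with no connectivity restriction.

**Theorem 1.** *Under (1), with access cost $Q$, the evolution over $[0,T]$ can be implemented to diamond-norm error $\varepsilon\in(0,1/2)$ with*
$$\text{depth }\ \tilde O(1+gT)\qquad\text{and size }\ \tilde O\big(Q(1+gT)\big).$$
*If there are no jumps, the circuit approximates the unitary evolution in operator norm and restores its ancillas, up to error $\varepsilon$.*

**Corollary 2.** *For a time-independent system given as a list of terms, one can take $Q=n+m$. In particular, suppose that all Hamiltonian terms and jumps have norm at most one and act on $O(1)$ qubits, and that each qubit meets $O(1)$ of them. Then, for $T\ge1$, depth $\tilde O(T)$ and size $\tilde O(nT)$ suffice.*

**Corollary 3.** *Let the sites form a cube in $\mathbb Z^D$, with $D$ and $\alpha>0$ fixed. Let $H(t)$ be 2-local, with one-site Pauli coefficients bounded by $1$ and two-site coefficients bounded by $|x-y|^{-\alpha}$. Suppose these can be computed to $r$ bits in time $\operatorname{poly}(\Lambda,r)$. Allow bounded-degree jumps as in Corollary 2. Then, for $T\ge1$, depth $\tilde O(GT)$ and size $\tilde O(nGT)$ suffice, where $G=\max(1,n^{1-\alpha/D})$.*

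Condition (1) sums the amplitudes of the jumps rather than their rates. The theorem is therefore weaker when very many weak jumps meet one site. The logarithmic powers are also large, and I have not optimized them.

### 1.3 Method and credit

Le Borgne and Marbach [1, §4.3] prove convergence of Sussmann's product by eliminating generators one at a time. Each elimination creates infinitely many brackets. These are controlled at the price of a loss in an exponential weight, and the loss equals the mass eliminated. Thus the mass controls the total loss, and the loss controls the mass.

Their key inequality can be read as saying that a Poisson branching process has total probability at most one. Here we run such a process. It bounds the error terms and also samples them, so they never have to be listed. We eliminate a generator using a shallow circuit that is correct to first order, sample the residual generator, and repeat with their bootstrap.

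I also use the following known ideas:

- Kirkwood–Salsburg equations and tree bounds [13];
- repeated interactions [14], dyadic sewing [15], and compressed storage of an environment [9];
- sampling of Hamiltonian terms [16], Zeno dynamics by unitary kicks [17], and compensation of product-formula errors [18];
- the hybrid argument of [19], and routing by sorting networks [20].

## 2. Words, samplers and gases

Fix a large absolute constant $C$ and put
$$B=\lceil C\Lambda\rceil,\qquad \kappa=k+1,\qquad q=\kappa B,\qquad \sigma=10^{-9}q^{-7}.$$
Call an error *negligible* if it is at most $n^3\operatorname{poly}(q)2^{-B/2}$, for an absolute polynomial. Since $q\le(n+1)B$, a sum of $(1+gT)\operatorname{poly}(q)$ negligible errors is at most $\varepsilon$ when $C$ is large.

Each site carries its qubit and a finite fermionic Fock space with a distinguished basis of modes, specified in Section 4. Different sites are different tensor factors, so their operators commute.

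A *letter* at a site is one of $1,X,Y,Z$, or one of $b+b^\dagger$ and $i(b^\dagger-b)$ for a basis mode $b$. A *word* $w$ is a nonempty list of letters with a phase in $\{\pm1,\pm i\}$. We also write $w$ for the product. Letters square to one and pairwise commute or anticommute. Hence every word is unitary and is either Hermitian or anti-Hermitian, and one can decide which in polynomial time.

The *footprint* of a word is the multiset of sites of its letters. Other objects $\gamma$ will also have nonempty footprints. We write $|\gamma|$ for the size of the footprint, and $x\in\gamma$ if it contains $x$. Two objects *touch* if their footprints share a site. The footprint of a family is the multiset union of the footprints of its members.

### Samplers

Let $\nu$ be a measure on objects with footprints. A *$(\beta,\mu)$-sampler* for $\nu$ is a randomized procedure that, given a site $x$, returns an object with sub-probability law
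$$\mu^{-1}e^{\beta|\gamma|}\,\mathbf 1[x\in\gamma]\,\nu(\mathrm d\gamma).$$
Otherwise it fails, and non-termination counts as failure. Its existence implies
$$\int e^{\beta|\gamma|}\,\nu(\mathrm d\gamma)\le n\mu. \tag{2}$$

Until Section 7, samplers use exact queries and exact random variables. A sampler fails as soon as one of its calls fails. We use three elementary rules.

1. Rejection lets us decrease $\beta$ or increase $\mu$.
2. Choosing randomly between a $(\beta,\mu_1)$-sampler and a $(\beta,\mu_2)$-sampler gives a $(\beta,\mu_1+\mu_2)$-sampler for the sum of the measures.
3. Randomly discarding or transforming objects, while keeping their footprints, preserves the parameters.

### Drives and series

A *drive* is a finite measure $\nu$ on pairs $(t,w)$, with $t\in[0,1]$ and $w$ an anti-Hermitian word, whose time marginal is absolutely continuous. Its *generator* is defined by $A_\nu(t)\,\mathrm dt=\int w\,\nu(\mathrm dt,\mathrm dw)$. We write $U_\nu$ for the solution at time $1$ of $U'=A_\nu U$, $U(0)=1$.

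A *series* is a finite measure on pairs $(d,w)$, with $d$ an integer and $1\le d\le|w|$. It *represents* the function $K(z)$ obtained by integrating $d\,z^{d-1}w$.

To convert a series to a drive, discard the Hermitian words, and give each remaining pair a time equal to the maximum of $d$ independent uniform variables. This time has density $d\,t^{d-1}$. The drive therefore has generator $\frac12(K(t)-K(t)^\dagger)$, and the sampler parameters are unchanged.

### Gases

A *gas* consists of a finite measure $\omega$ on *polymers* and a symmetric operator-valued function $F$ on finite families of polymers. Each polymer $\gamma$ has a footprint and an integer degree $1\le d(\gamma)\le|\gamma|$. We require $F(\varnothing)=1$ and the following.

- **(G1)** $F(S\sqcup S')=F(S)F(S')$ if $S$ and $S'$ do not touch.
- **(G2)** For $S\neq\varnothing$, $F(S)$ is the expectation of a random operator that is either zero or a word with the footprint of $S$. It can be drawn in $\operatorname{poly}(|S|,q)$ steps.

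In particular $\|F\|\le1$. The *partition function* is
$$Z(z)=\sum_{r\ge0}\frac1{r!}\int F(\gamma_1,\dots,\gamma_r)\prod_{i=1}^r z^{d(\gamma_i)}\omega(\mathrm d\gamma_i).$$

A drive $\nu$ defines a gas: all degrees are one, and $F$ is the time-ordered product. Ties have measure zero, and the Dyson series gives $Z(z)=U_{z\nu}$.

Partition functions are closed under adjoints, for real $z$, and under products. For a product, take the disjoint union of the two polymer spaces and set $F(S_1\sqcup S_2)=F_1(S_1)F_2(S_2)$.

## 3. The elimination lemma

**Lemma 4.** *Suppose that the measure $\omega$ of a gas has a $(\beta,\mu)$-sampler, and that $4\mu\le\delta<\beta$. Then, on $[0,1]$,*
$$Z'=(K_1+K_2)Z,\qquad K_1(z)=\int d(\gamma)z^{d(\gamma)-1}F(\gamma)\,\omega(\mathrm d\gamma),$$
*where $K_2$ is represented by a series with a $(\beta-\delta,\,8\mu^2/\delta)$-sampler.*

**Proof.** *Step 1: a formal identity.* Write $\int\cdots\,\mathrm DS$ for the sum and integral that define $Z$, including the powers of $z$. The binomial formula gives
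$$\int\sum_{E\subset S}G(E,S\setminus E)\,\mathrm DS=\iint G(E,S')\,\mathrm DE\,\mathrm DS'. \tag{3}$$
For a family $C$, put $Z[C]=\int F(C\sqcup S)\,\mathrm DS$. Then $Z[\varnothing]=Z$ and
$$Z'=\int d(\gamma)z^{d(\gamma)-1}Z[\{\gamma\}]\,\omega(\mathrm d\gamma). \tag{4}$$

Call $E$ *attached* to $C$ if every member of $E$ is joined to $C$ by a chain of touching members of $C\sqcup E$. Every $S$ splits uniquely into a part $E$ attached to $C$ and a part $S'$ that does not touch $C\sqcup E$. The indicator of the last condition is
$$\sum_{C'\subset S'}(-1)^{\#C'}\,\mathbf 1[\text{every member of }C'\text{ touches }C\sqcup E].$$
Using (G1), and (3) twice, we obtain
$$Z[C]=\iint(-1)^{\#C'}F(C\sqcup E)\,Z[C']\,\mathrm DE\,\mathrm DC'. \tag{5}$$
Here $E$ is attached to $C$, and every member of $C'$ touches $C\sqcup E$.

Define a *decomposition* $\pi$ of $S=(\gamma_1,\dots,\gamma_r)$ to be an ordered partition into $C_1,E_1,\dots,C_h,E_h$ such that:

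- $C_1$ consists of one polymer, denoted $\gamma_\pi$;
- each $C_i$ is nonempty, and each $E_i$, possibly empty, is attached to $C_i$;
- every member of $C_{i+1}$ touches $C_i\sqcup E_i$.

Put
$$F_\pi=(-1)^{\#C_2+\dots+\#C_h}F(C_1\sqcup E_1)\cdots F(C_h\sqcup E_h).$$
Substitute (5) repeatedly into (4), stopping whenever $C'=\varnothing$. Each further substitution raises the degree in $z$. Therefore $Z'=KZ$ as formal power series, where
$$K(z)=\sum_{r\ge1}\frac1{r!}\int z^{d(S)-1}\sum_\pi d(\gamma_\pi)F_\pi\prod_i\omega(\mathrm d\gamma_i) \tag{6}$$
and $d(S)$ is the total degree. The term $r=1$ is $K_1$. Let $K_2$ be the rest.

*Step 2: coding decompositions by trees.* The parent of a member of $E_i$ is a touching member of $C_i\sqcup E_i$ that is closer to $C_i$ within that family. The parent of a member of $C_{i+1}$ is a touching member of $C_i\sqcup E_i$. In both cases choose the least available index. Colour each vertex according to whether it lies in a $C_i$ or an $E_i$.

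This gives a two-coloured tree on $\{1,\dots,r\}$, rooted at $\gamma_\pi$, whose edges join touching polymers. It determines $\pi$: the level $i$ of a vertex is the number of $C$-coloured vertices on its path to the root, endpoints included. One can therefore test in polynomial time whether a given rooted coloured tree is such a code.

*Step 3: the branching process.* Call the sampler for $\omega$ at $x$ to obtain a first polymer. Give every polymer $\gamma$ that is generated a Poisson number of children, with mean $\delta|\gamma|$.

To generate a child, choose one of the $|\gamma|$ positions of the footprint uniformly, and call the sampler at that site. Fail unless this is the first position whose site belongs to the returned polymer $\gamma'$. The child then has law
$$(|\gamma|\mu)^{-1}e^{\beta|\gamma'|}\,\mathbf 1[\gamma'\text{ touches }\gamma]\,\omega(\mathrm d\gamma').$$

If the process ends with $r$ polymers, label them by a uniform permutation. For a vertex $\gamma$ with $c$ children, the Poisson probability and the factors $|\gamma|^{-1}$ combine to $e^{-\delta|\gamma|}\delta^c/c!$. Summing over the orders of its children cancels the $c!$. Thus, with respect to $\frac1{r!}\prod_i\omega(\mathrm d\gamma_i)$, the triple consisting of the family, the labelled tree and the starting vertex has density
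$$\delta^{r-1}\mu^{-r}e^{(\beta-\delta)|S|}. \tag{7}$$
This holds whenever the starting polymer contains $x$ and all edges join touching polymers. The density is zero otherwise.

Fail if $r=1$, or if the starting vertex is not the least index whose polymer contains $x$. Choose a new root and a two-colouring uniformly. Fail unless the result codes a decomposition $\pi$. Each pair $(S,\pi)$ with $r\ge2$ and $x\in S$ now has density (7) divided by $r2^r$.

Accept with probability
$$\frac{d(\gamma_\pi)}{d(S)}\cdot\frac r2\Big(\frac{2\mu}\delta\Big)^{r-2},$$
which is at most one because $\delta\ge4\mu$. The density becomes
$$\frac{\delta}{8\mu^2}\,e^{(\beta-\delta)|S|}\,\mathbf 1[x\in S]\,\frac{d(\gamma_\pi)}{d(S)}.$$
Finally, use (G2) independently on the factors of $F_\pi$ to draw an operator with expectation $F_\pi$. Fail if it is zero, and otherwise return this word together with $d(S)$.

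By (6), this is the required sampler. By (2) and $d\le|w|$, all the power series converge for $|z|<e^{\beta-\delta}$. The formal identity therefore holds on $[0,1]$. ∎

## 4. From a Lindbladian to a drive

Increase $g$, using rejection in the queries, so that $gT/\sigma^2$ is the next integer. Split $[0,T]$ into steps of length $\tau=\sigma^2/g$. There are at most $(1+gT)\operatorname{poly}(q)$ steps. We treat one of them, with a fresh environment.

Bisect the step $B$ times. The resulting intervals, of length $\Delta=\tau2^{-B}$, are called *bins*. For each jump $j$, place at $x_j$ fermionic annihilation operators $b_j(u)$. They depend linearly on real functions $u$ that are constant on bins, and satisfy $\{b_j(u),b_j(v)^\dagger\}=\int uv$. Different jumps use different modes. The distinguished modes are those of the orthonormal Haar basis, so a letter has a description of $O(q)$ bits.

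For a dyadic interval $I$, put
$$X_I=-i\int_IH(t)\,\mathrm dt+\sum_j\big(L_j\,b_j(\mathbf 1_I)^\dagger-L_j^\dagger\,b_j(\mathbf 1_I)\big).$$
This operator is anti-Hermitian and additive in $I$. Let $U_I$ be the time-ordered product of $e^{X_J}$ over the bins $J\subset I$. Let $U$ be this product for the whole step.

**Lemma 5.** *Applying $U$ with the environment in the vacuum, and then discarding the environment, simulates the step with negligible diamond-norm error. Without jumps, $U$ approximates the unitary evolution with negligible operator-norm error.*

**Proof.** Purify the input with a reference system. Just before bin $J$, the state $\psi$ is annihilated by every $b_j(\mathbf 1_J)$. Indeed, each term of an earlier $X_{J'}$ commutes or anticommutes with these operators.

Let $O$ act on the qubits and the reference, with $\|O\|\le1$. By (1), $\|X_J\|\le3n\sqrt{g\Delta}$. Expand
$$e^{-X_J}Oe^{X_J}=O+[O,X_J]+\tfrac12[[O,X_J],X_J]+O(\|X_J\|^3).$$
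In the state $\psi$, terms linear in the modes of bin $J$ have expectation zero. Among the quadratic terms, only $b_j(\mathbf 1_J)b_j(\mathbf 1_J)^\dagger$ survives, and it gives a factor $\Delta$. The expectation of $O$ therefore changes by
$$\Big\langle i\int_J[H,O]\,\mathrm dt+\Delta\sum_j\big(L_j^\dagger OL_j-\tfrac12\{L_j^\dagger L_j,O\}\big)\Big\rangle+O\big(n^3(g\Delta)^{3/2}\big).$$

The exact evolution has the same expansion, since $\|\mathcal L_t\|_\diamond\le4n^2g$ and $n^2g\Delta\le1$. It also contracts trace distance. Summing over bins gives error $O(n^32^{-B/2})$.

Without jumps, the operator-norm error per bin is $O((ng\Delta)^2)$. ∎

The sum of the local strengths of the $X_J$ can grow as $2^{B/2}$. The next proposition removes this growth.

**Proposition 6.** *We have $U=U_\nu$ for a drive $\nu$ with a $(2/\kappa,\,210\sigma)$-sampler.*

**Proof.** Put
$$\rho_i=105\,\sigma2^{-i/2},\qquad \beta_i=2/\kappa+i/q,\qquad e_i=64q(B-i)\rho_i^2 .$$
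Our choice of $\sigma$ gives $e_i\le\rho_i$ and $16\rho_i\le1/q$.

Let $|I|=\tau2^{-i}$. The Haar expansion of $\mathbf 1_I$ involves only the constant function and the strict ancestors of $I$. The absolute values of its coefficients sum to at most
$$\sqrt{|I|}\Big(1+\sum_{l\ge1}2^{-l/2}\Big)\le4\sqrt{|I|}.$$
For each Haar mode $b$, the operator $P_ab^\dagger-P_a^\dagger b$ is an anti-Hermitian word. We write it with one Pauli or identity letter at each site of $s(a)$ and one fermionic letter at the anchor. Likewise, we write $-iP_a$ for $a\in A_0$ with one letter at each site of $s(a)$.

A Hamiltonian query at a uniform time in $I$ gives a $(0,g|I|)$-sampler for the Hamiltonian terms of $X_I$. A jump query, followed by the choice of a Haar coefficient, gives a $(0,4\sqrt{g|I|})$-sampler for the other terms. Together they give a $(0,5\sqrt{g|I|})$-sampler.

All these words have size at most $\kappa$, so we may accept each with probability $e^{3|w|/\kappa}/21$. Attach a fresh uniform time in $[0,1]$. This gives a drive $\xi_I$ with constant generator $X_I$ and a $(3/\kappa,\rho_i)$-sampler.

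We prove by descending induction on $i$ that
$$U_I=U_{\xi_I+\eta_I}\quad\text{for a drive }\eta_I\text{ with a }(\beta_i,e_i)\text{-sampler}.$$
For $i=B$, take $\eta_I=0$, for which no sampler is needed.

Let $I'$ and $I''$ be the earlier and later halves of $I$. The partition function
$$Z(z)=U_{z(\xi_{I''}+\eta_{I''})}\,U_{z(\xi_{I'}+\eta_{I'})}$$
comes from a gas with a $(\beta_{i+1},4\rho_{i+1})$-sampler. Apply Lemma 4 with $\delta=1/q$. By additivity of $X_I$,
$$K_1=X_I+\int w\,\mathrm d\eta_{I'}+\int w\,\mathrm d\eta_{I''}.$$
The series for $K_2$ has a $(\beta_i,64q\rho_i^2)$-sampler. Since $Z(z)$ is unitary and $K_1$ is anti-Hermitian, $K_2$ is anti-Hermitian too.

Let $\eta_I$ be the sum of the drive obtained from $K_2$ and the drives $\eta_{I'},\eta_{I''}$ with their times redrawn uniformly. Then $\xi_I+\eta_I$ has generator $K_1+K_2$, so its evolution is $Z(1)=U_I$. The mass parameter of $\eta_I$ is $2e_{i+1}+64q\rho_i^2=e_i$.

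At $i=0$, the bound $\rho_0+e_0\le210\sigma$ proves the proposition. ∎

## 5. A parallel first-order approximation

Let $\nu$ be a drive whose words have size at most $q$. Suppose it has a $(\beta,\mu)$-sampler with $0<\beta\le1$ and $\mu\le210\sigma$. Set
$$\lambda=2^{-10},\qquad p(w)=\nu([0,1]\times\{w\})/\lambda .$$
For each site $x$,
$$\sum_{w\ni x}p(w)\le\mu/\lambda\le1. \tag{8}$$

The *root* of a word is the site of its first letter. Give each site $x$ a *seed register*. Its basis consists of $|\bot\rangle$ and the vectors $|w\rangle$, for anti-Hermitian words of size at most $q$ rooted at $x$. With sums taken over these words, put
$$|\phi_x\rangle=\sum_w\sqrt{p(w)}\,|w\rangle+\Big(1-\sum_wp(w)\Big)^{1/2}|\bot\rangle,\qquad G_x=\lambda\sum_w|w\rangle\langle w|\otimes w .$$
Let $\phi=\bigotimes_x\phi_x$ and $\theta=\pi/q$, and define
$$N=\sum_x\big(1-|\phi_x\rangle\langle\phi_x|\big),\qquad R=e^{i\theta N},\qquad V(y)=e^{yG_n}\cdots e^{yG_1}.$$

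Let
$$f(s)=c\left(\frac{\sin(s/(2q^3))}{s/(2q^3)}\right)^{2q},$$
where $c\le1$ makes $f$ a probability distribution on $\mathbb Z$. As a function on $\mathbb R$, its Fourier transform is supported in $[-q^{-2},q^{-2}]$. Define
$$W(z)=\prod_{s\in\mathbb Z}R^{-s}V(zf(s))R^s,\qquad \Phi(z)=\langle\phi|W(z)|\phi\rangle,$$
with larger $s$ on the left. The product converges because $f$ is summable. It is entire in $z$ and unitary for real $z$.

**Lemma 7.**

*(a) For real $z\to0$, $\Phi(z)^\dagger\Phi(z)=1+O(z^{q+1})$.*

*(b) The function $\Phi$ is the partition function of a gas. Its polymers of degree one have a $(\beta,4\mu)$-sampler and contribute $\int w\,\mathrm d\nu$ to $K_1$. Its other polymers have a $(\beta,\mu/4)$-sampler.*

Part (a) only asserts that certain Taylor coefficients vanish. We will not need a bound on the implied constant.

**Proof.** Write $G_x(s)=R^{-s}G_xR^s$. Expanding the exponentials gives
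$$W(z)=\sum_{d\ge0}\frac{z^d}{d!}\sum_{x_1,\dots,x_d}\ \sum_{s_1,\dots,s_d}\ \prod_if(s_i)\ \mathcal T\prod_iG_{x_i}(s_i), \tag{9}$$
where $\mathcal T$ orders the factors lexicographically by $(s,x)$.

(a) Apply a term of degree $1\le d\le q$ to $\phi$. It changes at most $d$ seeds, so the result lies in the subspace $N\le d$. Consider its component with $N=l$, where $1\le l\le d$.

Translating all the $s_i$ by $s$ multiplies this component of the operator product by $e^{-i\theta ls}$. The sum over a translation class therefore carries the factor
$$\sum_{s\in\mathbb Z}e^{-i\theta ls}\prod_if(s+s_i).$$
The Fourier transform of the product is supported in $[-1/q,1/q]$, whereas $\theta l\in[\pi/q,\pi]$. By Poisson summation, the factor is zero.

Hence $W(z)(\phi\otimes\psi)=\phi\otimes\Phi(z)\psi+O(z^{q+1})$. Unitarity of $W$ gives (a).

(b) In (9), expand each $G_x$ as a sum over words and take the expectation in $\phi$. Consider two consecutive factors at the same root $x$, whose times differ by $h$. Between them, the seed at $x$ is acted on by
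$$e^{i\theta h}\,1+(1-e^{i\theta h})\,|\phi_x\rangle\langle\phi_x|. \tag{10}$$
Choosing one summand in every gap cuts the factors at $x$ into consecutive blocks. A block contributes only if all its factors carry the same word $w$. It then contributes the scalar $p(w)\lambda^d$, where $d$ is its length.

Accordingly, take as polymers the pairs $(w,d)$ with $d\ge1$. Such a polymer has degree $d$ and weight
$$\omega(w,d)=p(w)(4\lambda)^d .$$
Its footprint is that of $w$, together with $d-1$ extra copies of the root.

For a family $S$, let $r_x$ and $d_x$ be the number and the total degree of its polymers rooted at $x$. Independently for each $x$, do the following.

1. Draw $d_x$ independent times from $f$ and sort them.
2. Order the $r_x$ polymers uniformly at random.
3. Assign consecutive blocks of times to the polymers, according to their degrees.

Let $Y$ be the product of the resulting copies of words, ordered by time, then root, then position in the sorted list. Let $\chi$ be the product of the scalars from (10), namely $e^{i\theta h}$ within a block and $1-e^{i\theta h}$ between blocks. Set
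$$F(S)=\mathbb E\Big[\,4^{-d(S)}\,\chi\,\prod_x\frac{r_x!}{d_x!}\ Y\Big]. \tag{11}$$
Grouping the factors of (9) by root produces $\prod_x1/d_x!$. Grouping the polymers in a partition function by root produces $\prod_x1/r_x!$. Therefore (11) has partition function $\Phi$.

Families that do not touch have different roots, independent random choices and commuting words. This gives (G1).

For $S\ne\varnothing$, the scalar in (11) has modulus at most $2^{-d(S)}\le1/2$. It is therefore a convex combination of $0,\pm1,\pm i$. By the commutation relations and $w^2=-1$, the operator $Y$ is a computable sign times the product of the words of the odd-degree polymers. Padding with identity letters gives the required footprint. This proves (G2).

We have $\omega(w,1)=4\lambda p(w)$ and $F(w,1)=w/4$, which gives the claims in degree one.

For the other polymers, sample $w$, choose $d\ge2$ with probability $2^{-(d-1)}$, and accept with probability $16(8\lambda e^\beta)^{d-1}\le1$. At site $x$, the resulting law is $(\mu/4)^{-1}e^{\beta(|w|+d-1)}\mathbf 1[x\in w]\,\omega(w,d)$, as required. ∎

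## 6. The bootstrap

Put $\zeta=ne^{-B}$.

**Proposition 8.** *Let $\nu$ be as in Section 5, and suppose that $\beta-2304\mu\ge1/\kappa$. There is a drive $\nu^+$, with words of size at most $q$ and a $(\beta-1152\mu,\ \mu/2)$-sampler, such that every unit vector $\psi$ satisfies*
$$\big\|W(1)(\phi\otimes U_{\nu^+}\psi)-\phi\otimes U_\nu\psi\big\|\le\sqrt{2\zeta}.$$

**Proof.** Consider $Z(z)=\Phi(z)^\dagger U_{z\nu}$. By Lemma 7(b), it is the partition function of a gas with a $(\beta,6\mu)$-sampler. Apply Lemma 4 with $\delta=1152\mu$.

The degree-one contributions to $K_1$ cancel, because $\int w\,\mathrm d\nu$ is anti-Hermitian. By (G2), the rest of $K_1$ is represented by a series with a $(\beta,\mu/4)$-sampler. The series for $K_2$ has mass parameter $8(6\mu)^2/\delta=\mu/4$. Thus $K=K_1+K_2$ is represented by a series with a $(\beta-\delta,\mu/2)$-sampler.

Convert this series to a drive and discard the words of size greater than $q$. Call the result $\nu^+$. Since $\beta-\delta\ge1/\kappa$, inequality (2) shows that words of size greater than $q$ have total mass at most $\zeta/2$ in the series.

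Lemma 7(a) and $\Phi(0)=1$ imply $\Phi\Phi^\dagger=1+O(z^{q+1})$, and hence $Z^\dagger Z=1+O(z^{q+1})$. Differentiating gives $K+K^\dagger=O(z^q)$. The Hermitian part of $K$ therefore comes entirely from pairs with $d>q$, and these have $|w|>q$. Consequently
$$\int_0^1\|K(z)-A_{\nu^+}(z)\|\,\mathrm dz\le\zeta .$$
Since $\|Z(z)\|\le1$, Duhamel's formula gives $\|\Phi(1)^\dagger U_\nu-U_{\nu^+}\|\le\zeta$.

The two unit vectors in the statement have inner product $\langle\Phi(1)^\dagger U_\nu\psi,\,U_{\nu^+}\psi\rangle$. Its real part is at least $1-\zeta$, which proves the bound. ∎

The quantity $\beta-2304\mu$ is unchanged by this step. As in [1], the loss of weight is paid for by the mass removed, so the step can be repeated indefinitely.

Start with the drive of Proposition 6 and discard its words of size greater than $q$. By (2), this changes $U$ by at most $\zeta$. Call the result $\nu_0$. Since $2304\cdot210\sigma\le1/\kappa$, Proposition 8 produces drives $\nu_1,\dots,\nu_q$. By (2), $\|U_{\nu_q}-1\|\le n2^{-q}$.

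Let $W_l$ be the unitary $W(1)$ built from $\nu_l$, with its own seeds. We have proved:

**Proposition 9.** *The product $W_0W_1\cdots W_{q-1}$ applies $U$ and returns all seeds to their initial states, with negligible error.*

## 7. The circuit

It remains to implement each $W_l$, on seeds initialized to $\phi$, with negligible error, depth $\operatorname{poly}(q)$ and size $Q\operatorname{poly}(q)$.

### 7.1 Truncating the product

Let $M=4q^3$. Then
$$\sum_{|s|>M}f(s)\le2\int_M^\infty\Big(\frac M{2s}\Big)^{2q}\mathrm ds\le2M4^{-q}.$$
We may therefore keep only $|s|\le M$, with negligible error. This leaves $2M+1$ layers $V(f(s))$, separated by powers of $R$.

### 7.2 Scheduling a layer

Given seed values $(w_x)$, a layer is an ordered product of rotations $e^{\lambda f(s)w_x}$, over those $x$ with $w_x\ne\bot$. Run $q$ rounds. In each round, execute every remaining rotation that touches no remaining rotation with a smaller root.

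Rotations in one round have disjoint footprints, and touching rotations keep their order. The schedule thus implements the layer unless some rotation is left over. In that case, following the blocking rotations backwards gives a *chain*: $q$ seed values with distinct roots, each touching the next.

We bound the probability of a chain in the state preceding any exact layer. Fix words $w_x$ for $x$ in a set $A$. Let $\Pi_A$ project the corresponding seeds onto these values. After $t$ powers of $R$ and any number of layers, the state $\Psi$ satisfies
$$\|\Pi_A\Psi\|\le\prod_{x\in A}\big((2t+1)\sqrt{p(w_x)}\,\big). \tag{12}$$
This holds initially, and layers commute with $\Pi_A$. For a power of $R$, formula (10) and $|\langle w_x|\phi_x\rangle|=\sqrt{p(w_x)}$ give
$$\|\Pi_AR^h\Psi\|\le\sum_{E\subset A}\Big(\prod_{x\in E}2\sqrt{p(w_x)}\Big)\|\Pi_{A\setminus E}\Psi\|.$$
This proves (12) by induction.

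By (8), the total $p$-mass of all words is at most $n\mu/\lambda$. The mass of the words touching a given word is at most $q\mu/\lambda$. Since $t\le2M+1$, the probability of a chain is at most
$$n\big((4M+3)^2q\mu/\lambda\big)^q\le n4^{-q},$$
by the choice of $\sigma$. Replacing every layer by its schedule therefore costs at most $2(2M+1)\sqrt n\,2^{-q}$, which is negligible.

### 7.3 Computing the seed values

To draw from $p$ at root $x$, run the sampler for $\nu_l$ at $x$. If it returns a word $w$ rooted at $x$, keep it with probability $(\mu/\lambda)e^{-\beta|w|}$. In all other cases return $\bot$.

This recursive procedure has recursion depth $O(B+q)$. Consider a run that returns a word, necessarily of size at most $q$. Every call in that run succeeded. In every construction above, the size of the output is at least the sum of the sizes returned by the direct calls. Hence there are at most $q$ calls at each recursion depth.

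Each call does $\operatorname{poly}(q)$ work of its own, counting a query or an elementary random draw as one step. We can therefore stop the procedure after $\operatorname{poly}(q)$ steps and return $\bot$, without changing its output law.

The discrete random draws are coins with computable biases, and uniform, geometric and Poisson variables. Each can be made from $\operatorname{poly}(q)$ random bits with total variation error $2^{-q}$. The same holds for queries and for the cell containing a uniform time in a dyadic interval. Draws from $f$ are truncated as in Section 7.1.

The remaining uniform real variables are used only in comparisons. Keeping $q$ bits of each changes the outcome with probability at most $\operatorname{poly}(q)2^{-q}$.

The seed value at $x$ is thus a function of its own $\operatorname{poly}(q)$ random bits. Its law $\tilde p$ is within $\operatorname{poly}(q)2^{-q}$ of $p$. Run the $n$ procedures in lockstep, with one use of the access circuit per step. Computing all the values reversibly, and later uncomputing them, takes depth $\operatorname{poly}(q)$ and size $Q\operatorname{poly}(q)$.

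Store the random bits in the state $|+\cdots+\rangle$. Identify each value that occurs with the normalized uniform superposition of the bit strings producing it. The stored state is then $\tilde\phi_x$, defined like $\phi_x$ with $\tilde p$ in place of $p$. The span of these superpositions is preserved by operations controlled on the value. It is also preserved by phase rotations about $|+\cdots+\rangle$, which implement the powers of $R$.

Since $\|\phi_x-\tilde\phi_x\|^2$ is at most the $\ell^1$ distance between the two laws, replacing $p$ by $\tilde p$ in the scheduled circuit has negligible effect.

### 7.4 Executing a round

We use a standard classical primitive. Given $N_0$ records consisting of a key and a value, each record can learn the least value stored under its key. One sorts with Batcher's network, performs a segmented prefix scan, and undoes the sort. The depth is polynomial in $\log N_0$ and the record length, and the size is $N_0$ times such a polynomial.

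With sites as keys, this primitive selects the rotations of a round. It also delivers the letters and a control bit of each selected word to the sites on which the word acts. These computations are performed reversibly and later undone.

To apply $e^{yw}$, write $w=iP$ with $P$ a Hermitian unitary, and take an ancilla in $|+\rangle$. Apply controlled-$P$, then $e^{iyX}$ on the ancilla, then controlled-$P$ again. The product is $e^{iyX\otimes P}$, which applies $e^{yw}$ and restores the ancilla. For controlled-$P$, each site applies its list of at most $q$ letters, and the phase of $P$ is applied on the control bit.

It remains to store the Fock spaces. Represent an occupation basis state by the sorted list of its occupied Haar modes. A fermionic letter toggles one mode and multiplies by a phase computable from the list.

The environment starts in the vacuum. Each site receives at most $2q^3(2M+1)$ letters during the whole step, so lists of that capacity never overflow. Toggling a given mode is an efficiently computable involution on lists, if it is defined to do nothing on overflow. It therefore has a reversible circuit of size $\operatorname{poly}(q)$.

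A round thus has depth $\operatorname{poly}(q)$ and size $n\operatorname{poly}(q)$.

### 7.5 Proof of Theorem 1

Lemma 5, Proposition 9 and Sections 7.1–7.4 implement one step with negligible error, depth $\operatorname{poly}(q)$ and size $Q\operatorname{poly}(q)$. All estimates hold with a reference system attached. There are at most $(1+gT)\operatorname{poly}(q)$ steps, so the total error is at most $\varepsilon$. Since $q=O(k\Lambda)$, the resource bounds follow.

Without jumps there is no environment. The estimates are then in operator norm on initialized ancillas, and the seeds are restored. ∎

## 8. Proofs of the corollaries

**Proof of Corollary 2.** For each site, tabulate the cumulative probabilities of its Hamiltonian terms and of its jump terms. The tables have at most $km$ entries in total. A query is a binary search in one table.

One step of $n$ simultaneous searches is a single use of the primitive in Section 7.4. The table entries are records, and each request is a record with value $+\infty$. Hence $Q=n+m$.

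In the bounded-degree case, expand each operator in Pauli strings and anchor each jump in its support. This gives $g=O(1)$ and $m=O(n)$. ∎

**Proof of Corollary 3.** Put $\Sigma=\sum_{0\le i\le(\log_2n)/D}2^{i(D-\alpha)}$. To sample a two-site term at $x$, proceed as follows.

1. Choose $i$ with probability $2^{i(D-\alpha)}/\Sigma$.
2. Choose an offset $v$ uniformly in $[-2^{i+1},2^{i+1})^D\cap\mathbb Z^D$, and one of the nine Pauli types uniformly.
3. Fail unless $2^i\le\|v\|_\infty<2^{i+1}$ and $x+v$ is a site.
4. Accept with probability $2^{i\alpha}$ times the absolute value of the coefficient. This is at most one.

Each term at $x$ is returned with probability equal to its absolute coefficient divided by $9\cdot4^D\,\Sigma$. One-site terms are sampled directly, and jumps are handled as in Corollary 2.

Thus $Q=n$ and $g=O(\Sigma)$. Finally, $\Sigma$ is $O(1)$ for $\alpha>D$, $O(\log n)$ for $\alpha=D$, and $O(n^{1-\alpha/D})$ for $\alpha<D$. ∎
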